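\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Z}{\mathbf Z}\newcommand{\R}{\mathbf R}\newcommand{\bP}{\mathbf P}
\newcommand{\SU}{{\rm SU}}\newcommand{\U}{{\rm U}}\newcommand{\I}{{\rm I}}
\newcommand{\g}{\mathfrak g}\newcommand{\bd}{\mathbf d}\newcommand{\bF}{\mathbf F}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cM}{\mathcal M}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}

\title{Surgery Polygons for Instanton Floer Homology in All Ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a Dehn surgery formula for $\U(N)$-instanton Floer homology for every $N\geq 2$. The integral Floer complexes of $N+1$ consecutive surgeries on a knot, with suitable bundles, form a contractible $N$-dimensional cube. This gives the surgery exact $(N+1)$-gon that Culler, Daemi and Xie established for $N\le 4$ and conjectured in general. We deduce that all the surgeries in such a sequence are computed by one complex of vector bundles on $\bP^{N-1}$, built from $N$ of them. In particular, their ranks are eventually polynomial in the surgery coefficient.
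\end{abstract}

\section{Introduction}

Most computations in rank two instanton Floer homology rest on excision and on Floer's exact triangle for Dehn surgeries \cite{F,BD}. Kronheimer and Mrowka extended the definition of instanton homology to bundles of any rank $N$ \cite{KM1}. Daemi and Xie proved an excision theorem in rank three and used it to construct the sutured invariant ${\rm SHI}^3_*$ \cite{DX}. Daemi, Iida and Scaduto then showed that this invariant is non-zero for taut sutured manifolds \cite{DIS}. The present article supplies the surgery formula, in every rank.

\subsection{Motivation}

Let $K$ be a framed knot in a closed, connected, oriented 3-manifold $Y$. Let $M$ be its exterior, $c\subset\partial M$ the framing curve, and $\gamma$ a 1-cycle in $M$. We call $(Y,K,\gamma)$ \emph{admissible} if $\gamma\cdot\Sigma$ is coprime to $N$ for some closed oriented surface $\Sigma\subset M$. Write $Y_n$ for $(-1/n)$-surgery on $K$, and put
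\[
\I_{n,w}:=\I^N_*(Y_n,\gamma+wc),\qquad n\in\Z,\quad w\in\Z/N.
\]
The integer surgeries on a knot $K'$ form such a sequence: take $K$ to be a meridian of $K'$.

\begin{question}\label{Q}
How are the groups $\I_{n,w}$ related to each other?
\end{question}

Let $[N]=\{0,\dots,N-1\}$, and for $S\subseteq[N]$ let $\sigma(S)$ be the sum of the elements of $S$. Culler, Daemi and Xie \cite{CDX} proposed that in rank $N$ the triangle is replaced by an exact $(N+1)$-gon, with terms
\begin{equation}\label{terms}
\bigoplus_{|S|=k}\I_{n+k,\,w+\sigma(S)},\qquad 0\le k\le N .
\end{equation}
They proved this for $N\le4$, using families of anti-self-dual metrics on ALE spaces, and conjectured it for all $N$. A version of the case $N=2$ is a main tool in recent work on cosmetic surgery \cite{DLM}.

\subsection{Statement of Results}

Our first theorem answers Question \ref{Q} for all $N$, with integer coefficients.

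\begin{thm}\label{T1}
Let $N\geq2$ and let $(Y,K,\gamma)$ be admissible. For any $n$ and $w$ there are finitely generated free abelian groups $C_S$, $S\subseteq[N]$, and a differential $\bd$ on $\bigoplus_SC_S$ with the following properties.
\begin{itemize}
\item[(i)] The component of $\bd$ from $C_S$ to $C_T$ vanishes unless $S\subseteq T$. The diagonal component makes $C_S$ a Floer complex for $\I_{n+|S|,\,w+\sigma(S)}$.
\item[(ii)] For $j\notin S$, the component from $C_S$ to $C_{S\cup\{j\}}$ induces, up to sign, the map of the surgery cobordism, equipped with a bundle that depends on $j$.
\item[(iii)] The complex $(\bigoplus_S C_S,\bd)$ is contractible.
\end{itemize}
Consequently, the groups \eqref{terms} are the homology groups of the terms of an exact $(N+1)$-gon, and they form the first page of a spectral sequence that converges to zero.
\end{thm}

Exact polygons are defined in Subsection \ref{exactness}. The maps that close up our polygon come from the contraction in (iii). We do not compare them with the geometrically defined maps of \cite{CDX}.

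Theorem \ref{T1} is a case of a sharper statement. Let $\Delta\subset\mathfrak{su}(N)$ be the set of $X$ such that the eigenvalues of $-iX$ lie in an interval of length less than $2\pi$. Let $\zeta=e^{\pm2\pi i/N}$, with the sign fixed in Subsection \ref{lanes}. For $J\subseteq[N]$, set
\[
F_J:=\{g\in\SU(N)\mid \zeta^{-j}g\notin\exp(\Delta)\text{ for all }j\in J\}.
\]
The conjugacy classes in $\SU(N)$ form an $(N-1)$-simplex, and $F_J$ is a face of codimension $|J|$. In particular, $F_{[N]}$ is empty.

\begin{thm}\label{T2}
Suppose that no projectively flat connection on the bundle associated to $(M,\gamma)$ has its holonomy along $c$ in $F_J$. Then $\bigoplus_{S\subseteq J}C_S$, with the induced differential, is contractible.
\end{thm}

The cubes for different values of $(n,w)$ can be assembled into one object. For a field $\Bbbk$, put $\I_n:=\bigoplus_w\I^N_*(Y_n,\gamma+wc;\Bbbk)$.

\begin{thm}\label{T3}
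There are an integer $r\geq1$, depending only on $N$, and a $\Z/2$-graded complex $\cF$ of vector bundles on $\bP^{N-1}_\Bbbk$ such that
\[
\mathbb H^*(\bP^{N-1},\cF(n))\cong \I_n^{\oplus r}\qquad\text{for all }n\in\Z.
\]
The complex $\cF$ is a finite sum of line bundles $\mathcal O(-1),\dots,\mathcal O(-N)$ tensored with Floer chain groups of $Y_1,\dots,Y_N$. Moreover:
\begin{itemize}
\item[(i)] $\dim\I_n$ agrees with a polynomial of degree at most $N-1$ for $n\gg0$, and with another such polynomial for $n\ll0$.
\item[(ii)] If the first polynomial has degree $k\geq 0$, then for every $J$ with $|J|\le k$ there is a projectively flat connection on $(M,\gamma)$ whose holonomy along $c$ lies in $F_J$.
\end{itemize}
\end{thm}

For $N=2$, part (i) should be compared with the dimension formula of Baldwin and Sivek for framed instanton homology \cite{BS}.

Since Theorem \ref{T1} holds in characteristic zero, it applies to the invariant of \cite{DX}. Let $K$ be a framed knot in the interior of a balanced sutured manifold. Write ${\rm SHI}^3_{n,w}$ for the rank three sutured homology of the $(-1/n)$-surgery, with $wc$ added to the 1-cycle of the closure.

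\begin{thm}\label{T4}
There is a spectral sequence converging to zero whose first page is
\[
{\rm SHI}^3_{n,w}\longrightarrow\bigoplus_{u\in\Z/3}{\rm SHI}^3_{n+1,u}\longrightarrow\bigoplus_{u\in\Z/3}{\rm SHI}^3_{n+2,u}\longrightarrow{\rm SHI}^3_{n+3,w}.
\]
\end{thm}

The idea of the proof is as follows. A holonomy perturbation can undo the surgery labelled $j$ on connections whose holonomy along $c$ lies in $\zeta^j\exp(\Delta)$. On those generators, the $j^{\rm th}$ map of the cube becomes an isomorphism at lowest energy. These $N$ open sets cover $\SU(N)$, so the lowest energy part of the cube is acyclic. The main difficulty is that the perturbed flat connections do not extend over the 2-handle. We therefore puncture the handle and prove an energy inequality on the resulting spherical end.

Combining holonomy perturbations with an energy filtration is Floer's idea \cite{F,BD}; see also \cite{Se}. Cubes of cobordism maps come from \cite{KM2,Sc}. Our covering argument is in the spirit of Varolgunes's Mayer--Vietoris theorem for commuting Hamiltonians \cite{V}. The algebra behind Theorem \ref{T3} is that of \cite{BGG,Be}.

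\subsection{Outline of Contents}

Section 2 constructs the cube. Section 3 proves Theorems \ref{T1}, \ref{T2} and \ref{T4}, and Section 4 proves Theorem \ref{T3}. The proofs of two analytical propositions are deferred to Section 5. Section 6 lists some open problems.

We use the standard compactness, transversality, gluing and orientation theory for instantons with holonomy perturbations, as in \cite{K}, \cite[Section 3]{KM1} and \cite{Do}. Connections have fixed determinant, gauge transformations have determinant one, and $F_A$ is the traceless curvature. We write $\g=\mathfrak{su}(N)$ and $\langle X,X'\rangle=-{\rm tr}(XX')$. Our convention is that $d+X\,d\theta$ has holonomy $e^X$ around $\R/\Z$.

\section{Cubes of Surgeries}

\subsection{Lanes and Walls}\label{lanes}

Identify $\partial M$ with $\mathbb T=(\R/\Z)^2$, with coordinates $(\varphi,\theta)$, so that the $\varphi$-circles are meridians and the $\theta$-circles are parallel to $c$. Let $\tau(\varphi,\theta)=(\varphi,\theta+\varphi)$. For $a\in\Z^N$ define
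\[
Y(a):=M\cup L_0\cup P_0\cup L_1\cup\dots\cup P_{N-2}\cup L_{N-1}\cup Q .
\]
The \emph{lanes} $L_j$ and the \emph{walls} $P_j$ are copies of $\mathbb T\times[0,1]$, and $Q$ is a solid torus in which the $\varphi$-circles bound. The inner boundary of $L_j$ is attached to the next piece by $\tau^{a_j}$. All other gluing maps are the identity. Thus $Y(a)=Y_{|a|}$, where $|a|=\sum a_j$.

Let $b_j$ be a $\varphi$-circle in the middle of $P_j$, and give $Y(a)$ the 1-cycle $\gamma+\sum b_j$. Since $b_j$ is homologous to $(a_{j+1}+\dots+a_{N-1})c$, the Floer homology of this pair is $\I_{|a|,\sum ja_j}$. Every pair $(n,w)$ arises in this way.

The determinant connection is taken to be trivial away from the cycle, so on each lane we have $\SU(N)$-connections. An annulus crossing $P_j$ with boundary parallel to $c$ meets $b_j$ once. Therefore, for a connection that is projectively flat on $P_j$, crossing the wall multiplies the holonomy along $c$ by a fixed scalar $e^{\mp 2\pi i/N}$. We define $\zeta^{-1}$ to be this scalar.

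A lane is a circle bundle over an annulus $\mathbb A$, with the $\theta$-circles as fibers. Let $Z^\circ$ be a circle bundle over $(\R\times\mathbb A)\setminus\{p\}$ with Euler number $\pm1$ on a small sphere around $p$. Adding a fixed point over $p$ gives a smooth 4-manifold $Z$. The function $t\in\R$ has one critical point on $Z$, of index two. So $Z$ is the trace of a surgery on a fiber, with framing $\pm1$ relative to the nearby fibers. We choose the sign so that the framing is $-1$. The circle action near the fixed point is then the Lefschetz model $(e^{i\psi}z_1,e^{-i\psi}z_2)$ on $\mathbf C^2$.

For $S\subseteq[N]$, replace $\R\times L_j$ by $Z$ in $\R\times Y(a)$ for each $j\in S$. This gives a cobordism $W(a,S)$ from $Y(a)$ to $Y(a+e_S)$, where $e_S=\sum_{j\in S}e_j$. Its 2-cycle is $\R\times(\gamma+\sum b_j)$. We write $W^\circ(a,S)$ for the complement of the fixed points.

\subsection{The Chain Complex}\label{complex}

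Choose a metric and a holonomy perturbation on each $Y(a)$, such that the critical points are irreducible and non-degenerate and the trajectories are regular. Let $C(a)$ be the Floer complex, with differential $f_\emptyset$.

Translating the copies of $Z$ independently in time gives a family of metrics and perturbations on $W(a,S)$ parametrized by $\R^S/\R$. When the copies move far apart, $W(a,S)$ breaks along the intermediate manifolds $Y(a+e_{S'})$. After a generic perturbation compatible with this breaking, the isolated instantons in the family define a map $f_S:C(a)\to C(a+e_S)$.

To fix signs, shift the $\Z/2$-gradings so that all the maps $f_{\{j\}}$ are even. Then choose orientation data on the cobordisms $W(a,\{j\})$ so that the two compositions around each square agree. The obstructions to these choices lie in $H^1$ and $H^2$ of the cubical complex $\R^N$ with $\Z/2$ coefficients, so they vanish.

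Let $E$ be the exterior algebra on odd generators $\eta_0,\dots,\eta_{N-1}$, with monomial basis $\eta_S$. For $J\subseteq[N]$, put
\[
K_J(a):=\bigoplus_{S\subseteq J}C(a+e_S)\otimes\eta_S,\qquad \bd:=\sum_{S\subseteq J}f_S\otimes\eta_S .
\]
With the usual orientations of $\R^S/\R$, the ends of the one-dimensional moduli spaces give $\bd^2=0$; see \cite[Section 6]{KM2} and \cite{Sc}. Two choices of the auxiliary data are related by a continuation map. This map respects the filtration by $|S|$ and is a homotopy equivalence on each vertex. Hence the homology of $K_J(a)$ is independent of the choices. The complex in Theorem \ref{T1} is $K_{[N]}(a)$, and properties (i) and (ii) hold by construction.

We shall use two kinds of freedom in these choices. First, the perturbations may be large, provided that the critical points are irreducible. Solutions on the cobordisms are then irreducible because their limits are.

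Second, we may use $W^\circ(a,S)$, with an end $(-\infty,0]\times S^3$ at each puncture and with solutions asymptotic there to the trivial connection $\Theta$. Without a perturbation on these ends, this is the usual description of the moduli spaces on $W(a,S)$. We may also perturb the Chern--Simons functional of $S^3$ along a path starting at zero, as long as $\Theta$ stays non-degenerate and is the only critical point. Indeed, a non-constant trajectory on $\R\times S^3$ then has positive instanton number. Breaking it off lowers the dimension by at least $4N$, so it does not affect moduli spaces of dimension at most one.

\section{Holonomy Perturbations and Exactness}

\subsection{A Class Function}

Let $\mathfrak t\subset\g$ be the diagonal subalgebra and $\Gamma\subset\mathfrak t$ the kernel of $\exp$. Then $\Delta\cap\mathfrak t$ is the open Voronoi cell of $\Gamma$. Thus $\exp$ embeds $\Delta$ as an open set, $\exp(\overline\Delta)=\SU(N)$, and ${\rm dist}(e^X,1)=|X|$ for $X\in\overline\Delta$.

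\begin{lemma}\label{cover}
The sets $\zeta^j\exp(\Delta)$, $j\in[N]$, cover $\SU(N)$.
\end{lemma}
\begin{proof}
Cut the unit circle at a point that is not an eigenvalue of $g$. This gives a logarithm of $g$ whose eigenvalues lie in an interval of length less than $2\pi$. Its trace is $2\pi ik$ for some integer $k$. Subtracting the scalar $2\pi ik/N$ gives an element of $\Delta$.
\end{proof}

For a class function $h$, define $\nabla h(g)\in\g$ by $\langle\nabla h(g),X\rangle=\frac{d}{ds}h(e^{sX}g)|_{s=0}$.

\begin{lemma}\label{h}
Any compact subset of $\Delta$ lies in the interior of a compact, convex, conjugation invariant neighborhood $\Omega\subset\Delta$ of $0$ with the following property. There is a smooth class function $h$ such that
\[
|\nabla h(g)|\le{\rm dist}(g,1)\qquad\text{for all }g.
\]
Equality holds exactly when $g=e^X$ with $X\in\Omega$, and in that case $\nabla h(g)=X$.
\end{lemma}
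\begin{proof}
Convolve $\frac12{\rm dist}(\cdot,\Gamma)^2$ on $\mathfrak t$ with a radial probability density that is smooth and is positive exactly on the open $\epsilon$-ball. The result is invariant under $\Gamma$ and the Weyl group. By the smooth Chevalley theorem \cite{Da}, applied to centralizers, it extends to a smooth class function $h$.

For $X\in\overline\Delta\cap\mathfrak t$ we have $\nabla h(e^X)=\sum_{\lambda\in\Gamma}p_\lambda(X-\lambda)$. Here $p_\lambda$ is the mass given to the cell $\lambda+\Delta$ by the density centered at $X$. The cell contains a cone of fixed angle and height with vertex $X$, so $p_0$ has a positive lower bound independent of $X$ and of small $\epsilon$. If $p_\lambda>0$, then $|X-\lambda|\le|X|+2\epsilon$. Therefore
\begin{align*}
|\nabla h(e^X)|^2&=\sum_\lambda p_\lambda|X-\lambda|^2-\tfrac12\sum_{\lambda,\mu}p_\lambda p_\mu|\lambda-\mu|^2\\
&\le|X|^2+(C\epsilon-C'p_0)(1-p_0)
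\end{align*}
with constants $C,C'>0$. For small $\epsilon$, the right side is less than $|X|^2$ unless $p_0=1$, in which case $\nabla h(e^X)=X$. The condition $p_0=1$ says that the eigenvalues of $-iX$ lie in an interval of length at most $2\pi-\sqrt2\,\epsilon$. Let $\Omega$ be the subset of $\g$ defined by this condition.
\end{proof}

\subsection{Perturbed Flat Connections on Circle Bundles}

Let $U$ be a connected principal $\R/\Z$-bundle, with generating vector field $\xi$, connection form $\alpha$ and curvature $\nu=d\alpha$. For an $\SU(N)$-connection $A$ on $U$, let $g_A(x)$ be the holonomy around the fiber through $x$. Define a section of the adjoint bundle by
\[
\Phi_A:=\nabla h(g_A).
\]
The derivative of $h(g_A)$ in the direction of a 1-form $v$ is the integral of $\langle\Phi_A,v\rangle$ over the fiber. So in dimension three, $*(\Phi_A\nu)$ is the gradient of the holonomy perturbation $\int h(g_A)\,\nu$, where the integral is over the base. The following lemma removes such a perturbation by a change of variables.

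\begin{lemma}\label{untwist}
Let $s\in[0,1]$ and suppose $F_A=s\Phi\nu$, where $\Phi=\Phi_A$.
\begin{itemize}
\item[(a)] The connection $A'=A-s\Phi\alpha$ is flat, $\Phi$ is parallel for both $A$ and $A'$, and $g_A=g_{A'}e^{s\Phi}$.
\item[(b)] Suppose $v$ solves the linearized equation $d_Av=s\dot\Phi\nu$, where $\dot\Phi$ is the derivative of $\Phi_A$ in the direction $v$. Then $v-s\dot\Phi\alpha$ is $d_{A'}$-closed. If it equals $d_{A'}f$, then $v-d_Af=s\Psi\alpha$, where $\Psi=\dot\Phi-[\Phi,f]$ is $A'$-parallel.
\item[(c)] Let $U_0\subset U$ be a connected invariant open set such that $\pi_1(U_0)\to\pi_1(U)$ is onto. Then $A$ is determined up to gauge by $A|_{U_0}$. If $v$ vanishes on $U_0$, then $v=d_Af$ for some $f$ vanishing on $U_0$.
\end{itemize}
\end{lemma}
\begin{proof}
The covariant derivative $d_Ag_A$ is an integral over the fiber of an expression linear in $\iota_\xi F_A$. Since $\iota_\xi\nu=0$, we get $d_A\Phi=0$, and (a) follows.

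Differentiating the same formula gives $d_A\dot\Phi+[v,\Phi]=0$. Hence
\[
d_{A'}(v-s\dot\Phi\alpha)=d_Av-s\dot\Phi\nu-s\big([v,\Phi]+d_A\dot\Phi\big)\wedge\alpha=0 .
\]
If this closed form equals $d_{A'}f$, then $v-d_Af=s\Psi\alpha$ by substitution. This 1-form is again a solution of the linearized equation, and the corresponding variation of $\Phi$ is $\Psi$. Thus $d_A\Psi+s[\Psi,\Phi]\alpha=0$, which says that $d_{A'}\Psi=0$. This proves (b).

For (c), the flat connection $A'$ and its parallel section $\Phi$ are determined by their restrictions to $U_0$. A $d_{A'}$-closed 1-form vanishing on $U_0$ has a primitive $f$ vanishing on $U_0$. Then $\Psi$ is parallel and vanishes on $U_0$, so it is zero.
\end{proof}

Orient $S^3$ as the boundary of a ball around the fixed point of $Z$, and let $\alpha$ be the standard connection form for the circle action. The action has weights $(1,-1)$, so $\alpha\wedge\nu<0$. We scale the round metric so that
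\begin{equation}\label{star}
*\nu=-\alpha .
\end{equation}

\begin{lemma}\label{sphere}
Consider the equation $F_A=s\Phi_A\nu$ on $S^3$. For $0\le s<1$, its only solution up to gauge is $\Theta$, which is non-degenerate. For $s=1$, its solutions up to gauge are the connections $X\alpha$ with $X\in\Omega$. The kernel of the linearization at $X\alpha$ is $\g\alpha+{\rm im}\,d_{X\alpha}$.
\end{lemma}
\begin{proof}
By Lemma \ref{untwist}(a), a solution is gauge equivalent to $X\alpha$ with $X$ constant and $X=s\nabla h(e^X)$. Then $|X|\le s\,{\rm dist}(e^X,1)\le s|X|$, and Lemma \ref{h} gives the description of the solutions.

By Lemma \ref{untwist}(b), any element of the kernel has the form $s\Psi\alpha$ modulo gauge, with $\Psi$ constant. At $\Theta$ the linearized equation reads $s\Psi=s^2\Psi$, so $s\Psi=0$ if $s<1$. For $s=1$, the function $X-\nabla h(e^X)$ vanishes on $\Omega$, which is the closure of its interior. So its derivative vanishes on $\Omega$, and all of $\g\alpha$ lies in the kernel.
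\end{proof}

\subsection{The Perturbed Equations}\label{equations}

Fix $a\in\Z^N$ and a set $J$ satisfying the hypothesis of Theorem \ref{T2}. The moduli space of projectively flat connections on $(M,\gamma)$ is compact. We can therefore choose $\Omega$ and $h$ so that all their holonomies along $c$ lie in
\[
O:=\bigcup_{j\in J}\zeta^j\exp({\rm int}\,\Omega).
\]

Choose a connection form $\alpha$ on $Z^\circ$ with these properties:
\begin{itemize}
\item it is flat and independent of $t$ for $t\ll0$ and near the two sides of $Z^\circ$;
\item it is independent of $t$ for $t\gg0$;
\item it is the standard form on the end $(-\infty,0]\times S^3$.
\end{itemize}
Its curvature is a thickened Dirac string running from $p$ to $t=+\infty$. For $S\subseteq J$, give the lane $L_j\subset Y(a+e_S)$ the outgoing form of $\alpha$ if $j\in S$, and the incoming flat form otherwise. Let $\nu_j$ be its curvature. Let $\pi$ be a small holonomy perturbation defined by loops in the interior of $M$, the same for all $S$. We perturb the Chern--Simons functional of $Y(a+e_S)$ so that its gradient is the Hodge dual of
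\begin{equation}\label{bF}
\bF(A):=F_A+*\nabla\pi(A)-\sum_j\Phi_A\nu_j .
\end{equation}

\begin{lemma}\label{generic}
For a generic small $\pi$ and every $S\subseteq J$, each critical point is non-degenerate, is irreducible on $M$, and has holonomy $g\in O$ along $c\subset\partial M$. Its holonomy along the fibers of $L_j$ is conjugate to $\zeta^{-j}g$.
\end{lemma}
\begin{proof}
Projectively flat connections on $(M,\gamma)$ are irreducible by admissibility, and their holonomies lie in $O$. Both conditions are open, so by compactness they persist for small $\pi$. The holonomy along the fibers is parallel in each lane, and crossing a wall multiplies it by $\zeta^{-1}$. This gives the last claim.

For non-degeneracy we use the Sard--Smale argument of \cite[Proposition 3.10]{KM1}. Holonomy functions in $M$ detect every infinitesimal deformation of an irreducible connection on $M$ that is not exact. So it is enough to show that an element of the kernel of the Hessian which is exact on $M$ is exact. This follows by moving inward one piece at a time. On the lanes we apply Lemma \ref{untwist}(c). On the walls and on $Q$ the connection is projectively flat, and the outer boundary carries the fundamental group.
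\end{proof}

Formula \eqref{bF} also defines $\bF$ on each punctured cobordism of the cube, where $\nu_j$ is the curvature of $\alpha$ if the $j^{\rm th}$ lane is a copy of $Z^\circ$. Give the spherical ends the product metric. Let $\chi:(-\infty,0]\to[0,\delta]$ be smooth, equal to $0$ near $0$ and equal to $\delta$ for $t\le-1$. Here $\delta>0$ is a small constant, fixed in Section 5. Regard $\chi$ as a function on the cobordism, supported on the spherical ends. We use the equation
\begin{equation}\label{ASD}
\bF(A)^++\chi\,(\Phi_A\nu)^+=0 .
\end{equation}
Far out on a spherical end, this is the gradient flow for the value $s=1-\delta$ in Lemma \ref{sphere}. So it is allowed by Subsection \ref{complex}. Define the \emph{energy} by
\[
\cE(A):=-\frac1{8\pi^2}\int\langle\bF(A)\wedge\bF(A)\rangle .
\]
The next two propositions are proved in Section 5.

\begin{prop}\label{energy}
The energy depends only on the limits and the homotopy class of $A$. It is additive under concatenation, and adding an instanton increases it by $1$. Every solution of \eqref{ASD}, for any metric in the family, has $\cE(A)\geq0$. Equality holds exactly when the following two conditions hold:
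\begin{itemize}
\item[(a)] $\bF(A)=0$ away from the spherical ends;
\item[(b)] on each spherical end, $A$ is gauge equivalent to $X(t)\alpha$, where $X(0)\in\Omega$ and $\dot X=\chi X$.
\end{itemize}
\end{prop}

\begin{prop}\label{regular}
On a cobordism with one handle, a solution of energy zero with $X(0)\in{\rm int}\,\Omega$ is regular and has index zero.
\end{prop}

A solution of energy zero is independent of $t$ on $\R\times M$, in temporal gauge. In particular, its two limits have the same restriction to $M$.

\begin{lemma}\label{bijection}
Let $S\subseteq J$ and $j\in J\setminus S$. Solutions of energy zero on $W^\circ(a+e_S,\{j\})$ correspond bijectively, through their incoming limits, to the critical points on $Y(a+e_S)$ with $g\in\zeta^j\exp(\Omega)$. The same holds for the outgoing limits and $Y(a+e_S+e_j)$. In both cases $e^{X(0)}$ is conjugate to $\zeta^{-j}g$.
\end{lemma}
\begin{proof}
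Let $Z'$ be the complement of the spherical end in $Z^\circ$. Its fibers are null-homotopic, and the projection to $\mathbb A$ is an isomorphism on $\pi_1$. So both the incoming and the outgoing lane carry $\pi_1(Z')$. By Lemma \ref{untwist}(c) and Proposition \ref{energy}, a solution of energy zero is determined by either limit. Its fiber holonomy in $Z'$ is parallel, hence conjugate to $e^{X(0)}\in\exp(\Omega)$.

Conversely, let $x$ be a critical point at either end whose fiber holonomy in $L_j$ is $e^X$ with $X\in\Omega$. Then $\Phi_x$ is the logarithm of this holonomy. So the flat connection $x-\Phi_x\alpha$ has trivial holonomy on the fibers, and it descends to $\mathbb A$ together with $\Phi_x$. Pull this pair back to $Z'$ and add $\Phi_x\alpha$. The result satisfies $\bF=0$, and near the sides of $Z'$ it agrees with the pull-back of $x$. Extend it by $x$ outside the lane, and by $X(t)\alpha$ on the spherical end.
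\end{proof}

\subsection{Exactness}\label{exactness}

\begin{proof}[Proof of Theorem \ref{T2}]
We compute $K_J(a)$ with the data of Subsection \ref{equations}. To achieve regularity we add secondary perturbations. These can be taken arbitrarily small, and on the 3-manifolds they can be taken to vanish near the critical points \cite[Proposition 3.18]{KM1}. The energy is still defined using \eqref{bF}.

\emph{Step 1: a filtration.} For a homotopy class $z$ of connections on a cobordism, the number ${\rm ind}(z)-4N\cE(z)$ depends only on the limits, and it is additive. Fix a reference connection on $Y(a)$ with non-degenerate Hessian. For a generator $y$ of $C(a+e_T)$, choose a class $z$ on $W^\circ(a,T)$ from the reference connection to $y$, and set
\[
\ell(y):={\rm ind}(z)+|T|-4N\cE(z).
\]
A solution contributing to the entry of $\bd$ from $x\in C(a+e_S)$ to $y\in C(a+e_T)$ has index $1-|T\setminus S|$. So its energy $\cE$ satisfies
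\[
\ell(y)-\ell(x)=1-4N\cE .
\]
Write $\bd=\sum_\cE\bd_\cE$ accordingly. There are finitely many pairs $(x,y)$, and hence finitely many possible values of $\cE$.

\emph{Step 2: the lowest term.} Consider a sequence of secondary perturbations tending to zero, with solutions from $x$ to $y$ of energy $\cE\le0$. A subsequence converges to a broken solution of the original equations, possibly with bubbles. Bubbles and non-constant trajectories on cylinders have positive energy. The other pieces have non-negative energy by Proposition \ref{energy}. Hence $\cE=0$, there are no bubbles or non-constant trajectories, and every piece has energy zero.

For small secondary perturbations we conclude that $\bd_\cE=0$ for $\cE<0$, and therefore that $\bd_0^2=0$. We also conclude that $\bd_0$ only connects generators with the same restriction to $M$. Thus $(K_J(a),\bd_0)$ is a direct sum of subcomplexes $K^\rho$, indexed by these restrictions $\rho$.

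\emph{Step 3: acyclicity.} Fix $\rho$. By Lemma \ref{generic}, its holonomy along $c$ lies in $\zeta^j\exp({\rm int}\,\Omega)$ for some $j\in J$. Let $j\notin S$. By Lemma \ref{bijection}, the solutions of energy zero give a bijection between the generators of $K^\rho$ at $S$ and those at $S\cup\{j\}$. By Proposition \ref{regular} these solutions are regular and have index zero, so each persists uniquely under a small perturbation. By Step 2, no other solutions contribute to $\bd_0$ on this edge. Hence the component of $\bd_0$ from $S$ to $S\cup\{j\}$ on $K^\rho$ is a signed bijection of bases.

Filter $K^\rho$ by $|S\setminus\{j\}|$. The associated graded complex is a sum of mapping cones of isomorphisms. So $(K_J(a),\bd_0)$ is acyclic. It is finitely generated and free, so it has a contraction $\mathbf k$, which we may take to lower $\ell$ by exactly $1$. Then $\bd\mathbf k+\mathbf k\bd$ is the identity plus a map that strictly lowers $\ell$. This chain map is both invertible and null-homotopic. Therefore $(K_J(a),\bd)$ is contractible.
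\end{proof}

An \emph{exact $(N+1)$-gon} consists of groups $C_k$ and maps $f^j_k:C_j\to C_k$ for $j\le k\le j+N+1$, periodic in the indices with period $N+1$, such that
\[
\sum_{l=j}^kf^l_kf^j_l=\begin{cases}0&k\le j+N,\\ {\rm id}&k=j+N+1.\end{cases}
\]
In particular, $f^j_j$ is a differential on $C_j$.

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{cover}, $F_{[N]}$ is empty. So Theorem \ref{T2} gives a contraction $\mathbf k$ of $K_{[N]}(a)$. The spectral sequence is the one associated to the filtration by $|S|$.

Put $C_k=\bigoplus_{|S|=k}C_S$ for $0\le k\le N$. For $j\le k$, let $f^j_k$ be the component of $\bd$ from $C_j$ to $C_k$. For $k\le j$, let $f^j_{k+N+1}$ be the component of $\mathbf k$ from $C_j$ to $C_k$. The polygon relations are components of the identities $\bd^2=0$ and $\bd\mathbf k+\mathbf k\bd={\rm id}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
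A closure of the sutured manifold gives an admissible triple, with $\Sigma$ the distinguished surface $\bar R$. By definition, ${\rm SHI}^3_*$ is a simultaneous generalized eigenspace of finitely many commuting operators \cite[Section 5]{DX}. Each is defined by inserting a $\mu$-class of a point or of $\bar R$, or by adding $\bar R$ to the 2-cycle.

Make this insertion in $\{0\}\times M$, and let the positions of the handles range over $\R^S$. This defines a filtered chain map of $K_{[3]}(a)\otimes\mathbf C$ which induces the given operator on the first page. The operators thus act on the spectral sequence of Theorem \ref{T1}, and they commute from the first page on. So the spectral sequence splits into generalized eigenspaces, each converging to zero.
\end{proof}

\section{Surgery Sheaves}

\subsection{Periodicity}

\begin{lemma}\label{periodic}
There is a subgroup $\Lambda$ of finite index in $\{\lambda\in\Z^N\mid|\lambda|=0\}$, contained in $N\Z^N$ and depending only on $N$, such that the complexes $C(a)$ and the maps $f_S$ can be chosen to be $\Lambda$-periodic.
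\end{lemma}
\begin{proof}
Let $\lambda\in N\Z^N$ with $|\lambda|=0$, and put $s_j=\lambda_0+\dots+\lambda_{j-1}$. Define a diffeomorphism $Y(a)\to Y(a+\lambda)$ as $\tau^{s_j}$ on $L_j$, as $\tau^{s_{j+1}}$ on $P_j$, and as the identity on $M$ and $Q$. It extends to the cobordisms, since $\tau^s$ extends over $Z$ as rotation of the fibers by $s\varphi$.

The ${\rm PU}(N)$-bundle on a wall is obtained by gluing trivial bundles along the middle torus by $\exp(\theta u)$, where $u\in\mathfrak t$ and $\exp(u)$ generates the center. Put $m_j=s_1+\dots+s_j\in N\Z$. Lift the diffeomorphism to the bundle by multiplying by $\exp(m_j\varphi u)$ on $L_j$ and on the adjacent halves of the walls. On $Q$, use the $(m_{N-1}/N)^{\rm th}$ power of a fixed map $Q\to\SU(N)$ extending $\exp(N\varphi u)$. These formulas are additive in $\lambda$, so they define a group action on the whole system of cobordisms and bundles.

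The action is free on the set of pairs $(a,S)$. So the metrics and perturbations can be chosen equivariantly, by induction on $|S|$. The two obstructions to choosing the signs of Subsection \ref{complex} equivariantly lie in $H^1$ and $H^2$ of the quotient of $\R^N$ by the lattice, with $\Z/2$ coefficients. Each is killed by replacing the lattice with twice itself. So we may take $\Lambda=\{\lambda\in4N\Z^N\mid|\lambda|=0\}$.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

We work over $\Bbbk$. Let $C_p$ be the direct sum of the $C(a)$ over $a\in\Z^N/\Lambda$ with $|a|=p$. It is finite dimensional. Each value of $\sum ja_j$ modulo $N$ occurs the same number $r$ of times, so $H(C_p)=\I_p^{\oplus r}$. Put
\[
\mathcal K:=\bigoplus_pC_p\otimes E .
\]
We say that $C_p\otimes\eta_S$ has \emph{position} $p$ and \emph{degree} $p-|S|$. The differential $\bd$ preserves the degree and does not decrease the position. The part of $\mathcal K$ in each degree is a finite sum of cubes $K_{[N]}(a)$, so it is acyclic by Theorem \ref{T1}.

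Signed right multiplication by $\eta_j$ is an operator $\rho_j$ on $\mathcal K$ that preserves the position and lowers the degree by one. These operators anticommute with each other and with $\bd$. Let $R=\Bbbk[x_0,\dots,x_{N-1}]$ with $\deg x_j=1$, and define
\[
\cM:=\Big(R\otimes\mathcal K,\ \bd+\sum_jx_j\rho_j\Big).
\]
This is a $\Z/2$-graded complex of graded free $R$-modules.

\emph{The homology of $\cM$.} In degree $n$, filter $\cM$ by the subcomplexes where the position is at least $p$. They are finite dimensional and exhaust $\cM_n$. The graded piece at $p$ is the tensor product of $C_p$ with a homogeneous part of the Koszul complex $(R\otimes E,\sum x_j\rho_j)$. The homology of the Koszul complex is spanned by $1\otimes\eta_{[N]}$. Hence
\begin{equation}\label{HM}
H(\cM)_n\cong H(C_{n+N})=\I_{n+N}^{\oplus r}.
\end{equation}

\emph{Comparison with the \v Cech complex.} For each $k$, the quotient $\cM/(x_0^k,\dots,x_{N-1}^k)\cM$ has a finite filtration whose graded pieces are copies of $\mathcal K$. So it is acyclic. Equivalently, the tensor product of $\cM$ with the Koszul complex on the $x_j^k$ is acyclic. Passing to the limit over $k$ shows that $\cM$ is quasi-isomorphic to its \v Cech complex $\bigoplus_{S\neq\emptyset}\cM[x_j^{-1};\,j\in S]$.

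\emph{A finite model.} Let $\mathcal K'\subset\mathcal K$ be the part of degree at most $0$. Let $\mathcal K''\subset\mathcal K'$ be the part of position at least $1$. Both are preserved by $\bd$ and by the $\rho_j$. The space $\mathcal K''$ is finite dimensional: it involves only the positions $1,\dots,N$ and the degrees $1-N,\dots,0$.

In each degree, $R\otimes(\mathcal K/\mathcal K')$ has a finite filtration with acyclic pieces, so it is acyclic. The quotient $\mathcal K'/\mathcal K''$ is $\bigoplus_{p\le0}C_p\otimes E$. By the proof of \eqref{HM}, the homology of $R\otimes(\mathcal K'/\mathcal K'')$ lies in degrees at most $-N$. This homology therefore vanishes when any $x_j$ is inverted. It follows that $R\otimes\mathcal K''\to\cM$ is a quasi-isomorphism after inverting any $x_j$.

Let $\cF$ be the complex of sheaves associated to $R\otimes\mathcal K''$, twisted by $\mathcal O(-N)$. It has the form stated in the theorem. Its \v Cech complex gives $\mathbb H^*(\cF(n))\cong H(\cM)_{n-N}\cong\I_n^{\oplus r}$.

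\emph{Proof of (i).} Let $\mathcal H$ be the homology sheaf of $\cF$, which is coherent. By Serre vanishing, $\mathbb H^*(\cF(n))=H^0(\mathcal H(n))$ for $n\gg0$. So $r\dim\I_n$ is the Hilbert polynomial of $\mathcal H$ for $n\gg0$. Serre duality reduces the case $n\ll0$ to the same statement for $\cF^\vee$.

\emph{Proof of (ii).} Suppose that no holonomy lies in $F_J$. Apply the argument for \eqref{HM} to the variables $x_j$ with $j\notin J$. It shows that $\cM/(x_j;\,j\in J)\cM$ is quasi-isomorphic to a direct sum of cubes $K_J(a)$. These are acyclic by Theorem \ref{T2}. Hence the tensor product of $\cF$ with the Koszul complex on the $x_j$, $j\in J$, is acyclic.

By Nakayama's lemma, the support of $\mathcal H$ is then disjoint from the linear subspace $\{x_j=0,\ j\in J\}$. If the Hilbert polynomial has degree $k$, this support has dimension $k$, and so it meets every linear subspace of codimension at most $k$. Thus $|J|>k$. \qed

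\section{Analysis on the Spherical End}

\subsection{A Quadratic Estimate}

For a connection $A$ on $S^3$, put
\[
B(A):=*(F_A-\Phi_A\nu),\qquad V(A):=\Phi_A\alpha=-*(\Phi_A\nu).
\]
The last equality is \eqref{star}. Thus $B$ is the gradient of the perturbed Chern--Simons functional with $s=1$. Its derivative $H_A$ is symmetric. Norms and inner products are those of $L^2(S^3)$ unless indicated otherwise.

\begin{lemma}\label{quadratic}
There is a constant $C_0$ such that $\langle B(A),V(A)\rangle\le C_0\|B(A)\|^2$ for all $A$. For $X\in{\rm int}\,\Omega$, we also have $|\langle B(A),V(A)\rangle|\le C_0\|B(A)\|^2$ for all $A$ in an $L^2_1$-neighborhood of $X\alpha$.
\end{lemma}
\begin{proof}
The difference $\Phi_{A+v}-\Phi_A$ is bounded pointwise by a multiple of the integral of $|v|$ over the fiber. The second order Taylor remainder is bounded by a multiple of the square of this integral. Since $L^2_1\subset L^4$, we obtain the following estimates in $L^2$:
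\begin{equation}\label{taylor}
\begin{aligned}
B(A+v)&=B(A)+H_Av+O(\|v\|_{L^2_1}^2),\\
V(A+v)&=V(A)+O(\|v\|).
\end{aligned}
\end{equation}

Fix $X_0\in\Omega$. Let $\mathcal S\subset L^2_1$ be the $L^2$-orthogonal complement of $\g\alpha+{\rm im}\,d_{X_0\alpha}$. By the implicit function theorem, every connection near $X_0\alpha$ is gauge equivalent to $A=X\alpha+v$, with $X$ near $X_0$ and $v\in\mathcal S$ small. By Lemma \ref{sphere}, $H_{X_0\alpha}$ is injective on $\mathcal S$. Elements of $\mathcal S$ are in Coulomb gauge, so ellipticity gives $\|v\|_{L^2_1}\le C\|H_{X\alpha}v\|$ for $v\in\mathcal S$ and $X$ near $X_0$.

Write $y=\nabla h(e^X)$. Then $B(X\alpha)=-(X-y)\alpha$ and $V(X\alpha)=y\alpha$. Since $B$ maps $\g\alpha$ to itself, so does $H_{X\alpha}$. By symmetry, $H_{X\alpha}v$ is orthogonal to $\g\alpha$. It now follows from \eqref{taylor} that, on a small neighborhood of $X_0\alpha$,
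\[
|X-y|+\|v\|_{L^2_1}\le C\|B(A)\|
\]
and
\[
\langle B(A),V(A)\rangle=-\|\alpha\|^2\langle X-y,y\rangle+O\big(\|v\|^2_{L^2_1}+|X-y|\,\|v\|\big).
\]
The error term is thus at most $C\|B(A)\|^2$. Lemma \ref{h} gives $|y|\le|X|$, so
\[
-\langle X-y,y\rangle=\tfrac12\big(|y|^2-|X|^2+|X-y|^2\big)\le\tfrac12|X-y|^2 .
\]
This proves the first inequality near $X_0\alpha$. Near a point of $({\rm int}\,\Omega)\alpha$ we can take $X\in\Omega$, so that $X=y$, and the second inequality follows. Finitely many such neighborhoods cover $\Omega\alpha$, so the constant is uniform.

It remains to prove the first inequality away from the critical set. Suppose $\|B(A_k)\|\to0$. The curvatures are bounded in $L^2$, so by Uhlenbeck's theorem a subsequence converges weakly in $L^2_1$ after gauge transformations. Then $\Phi_{A_k}$ converges in $L^2$, and hence so does $F_{A_k}$. In Coulomb gauge, the convergence is therefore strong in $L^2_1$. The limit is a critical point, so it is gauge equivalent to a point of $\Omega\alpha$. Consequently, $\|B\|$ has a positive lower bound outside the gauge orbits of the neighborhoods above. Since $V$ is bounded, the inequality holds there as well.
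\end{proof}

From now on we fix $\delta<\min(1,1/(2C_0))$. We also require it to be small compared with the non-zero eigenvalues of the extended Hessian at $\Theta$.

\begin{proof}[Proof of Proposition \ref{energy}]
The perturbation terms in \eqref{bF} have disjoint supports. Each has zero wedge product with itself, because $\nu_j$ is pulled back from a 3-manifold and $*\nabla\pi$ has no $dt$ component. Integration of $\langle F_A,\Phi_A\rangle\wedge\nu_j$ along the fibers gives $\pm d(h(g_A))\wedge\nu_j$, which is exact. The cross term with $\pi$ integrates to a multiple of $\int\frac{d}{dt}\pi(A)\,dt$. So $\cE$ is the Chern--Weil integral plus terms that depend only on the limits. This proves the first two sentences of the proposition.

Away from the spherical ends, a solution has $\bF^+=0$, so that $-\langle\bF\wedge\bF\rangle=|\bF|^2\,{\rm vol}$. On a spherical end, in temporal gauge, \eqref{ASD} reads
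\[
\dot A=-B(A)+\chi V(A).
\]
The contribution of a time slice to $8\pi^2\cE$ is
\[
-2\langle\dot A,B\rangle=2\|B\|^2-2\chi\langle B,V\rangle\geq\|B\|^2,
\]
by Lemma \ref{quadratic}. So $\cE\geq0$, with equality exactly when $\bF=0$ away from the spherical ends and $B=0$ on them.

In that case, Lemma \ref{sphere} lets us take $A(0)=X\alpha$ with $X\in\Omega$. The equation becomes the ordinary differential equation $\dot A=\chi V(A)$. Since $\Omega$ is convex and contains $0$, its unique solution for $t\le0$ is $X(t)\alpha$ with $\dot X=\chi X$.
\end{proof}

\subsection{Regularity}

\begin{proof}[Proof of Proposition \ref{regular}]
Let $A$ be the solution and $W^\circ$ the punctured cobordism. The connection $A$ solves both of the equations
\[
\bF^\pm\pm\chi(\Phi\nu)^\pm=0 .
\]
On the spherical end these read $\dot A\pm B-\chi V=0$. Let $L^\pm$ be their linearizations, combined with $d_A^*$. They act on Sobolev spaces with a small weight $\epsilon\ll\delta$ that forces exponential decay on the spherical end. Then $L^+$ is the deformation operator of $A$. We show that both operators are injective and that their indices add up to zero. It follows that both have index zero and are surjective.

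\emph{Injectivity.} Let $L^\pm v=0$. Then $A+sv$ satisfies the corresponding equation up to an error $O(s^2)$. Write $\bF(A+sv)=s\,Dv+O(s^2)$ away from the spherical end, and $B(A+sv)=s\,Hv+O(s^2)$ on it. The path $X(t)$ stays in a compact subset of ${\rm int}\,\Omega$, so the two-sided estimate of Lemma \ref{quadratic} applies to $A+sv$ for small $s$. The computation in the previous proof gives
\[
\pm8\pi^2\cE(A+sv)\geq s^2\Big(\int|Dv|^2+\int_{-\infty}^0\|Hv\|^2dt\Big)+O(s^3).
\]
The left side is $\pm8\pi^2\cE(A)=0$, because $v$ decays. Hence $Dv=0$ and $Hv=0$.

We claim that $v=d_Af$ for some $f$. Let $U_1$ be the union of the incoming end, the part of $W^\circ$ outside $Z^\circ$, and a collar of the sides of $Z^\circ$. On $U_1$, the equation $Dv=0$ says that in temporal gauge $v$ is independent of $t$. Its value lies in the kernel of the Hessian at the incoming limit, and is therefore exact. After subtracting an exact form, we may assume that $v=0$ on $U_1$. By Lemma \ref{untwist}(c), we may then assume that $v=0$ away from the spherical end. On that end, in temporal gauge, $v$ satisfies $\dot v=\chi V'v$, where $V'$ is the derivative of $V$. This operator is bounded on $L^2$ and $v(0)=0$, so $v$ vanishes there as well. This proves the claim.

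Now return to the original $v=d_Af$. Since $v$ decays exponentially, $f$ is bounded on the spherical end. It decays on the other two ends, because their limits are irreducible. Integrating by parts gives $\|v\|^2=\langle f,d_A^*v\rangle=0$.

\emph{The indices.} The operator $L^-$ is a perturbed anti-self-duality operator on $W^\circ$ with the opposite orientation. We glue the two copies along all three ends. On the two ends with irreducible limits, the limiting operators match.

Let $\widehat H$ be the extended Hessian at $\Theta$ for $s=1$, acting on $\Omega^0\oplus\Omega^1$. After conjugating away the weights, the limiting operator on the incoming spherical end of $W^\circ$ is $\widehat H-\delta V'+\epsilon$. On the outgoing spherical end of the reversed copy it is $\widehat H+\delta V'-\epsilon$. Join these by the path
\[
\widehat H-u\delta V'+u\epsilon,\qquad -1\le u\le1 .
\]
By Lemma \ref{sphere}, the kernel of $\widehat H$ is the sum of the constant sections $\g$ and the space $\g\alpha$. The operator $V'$ is zero on the first and is the identity on the second. So $N^2-1$ eigenvalues equal $u\epsilon$, and $N^2-1$ eigenvalues equal $u(\epsilon-\delta)$. No other eigenvalue crosses zero. The spectral flow of the path therefore vanishes.

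It follows that ${\rm ind}\,L^++{\rm ind}\,L^-$ is the index of the anti-self-duality operator on the double of $W^\circ$. That index is $4N\kappa-(N^2-1)(e+{\rm sign})/2$, where $\kappa$ is the topological energy of the bundle and $e$ is the Euler characteristic. By the reflection symmetry, $\kappa={\rm sign}=0$. The manifold $W^\circ$ is a 2-handle cobordism with a ball removed, so $e=0$. Hence the sum of the indices is zero.
\end{proof}

\section{Questions and Conjectures}

For $N=2$ and $|J|=1$, the complex $K_J(a)$ is the mapping cone in Floer's triangle. Its homology is the Floer homology of the 0-surgery on $K$. For general $N$ and $|J|=N-1$, the face $F_J$ is a single central element. So Theorem \ref{T2} shows that $K_J(a)$ is acyclic if the corresponding bundle on the 0-surgery has no projectively flat connection. We have not identified its homology in general.

\begin{question}
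For $|J|=N-1$, is $K_J(a)$ homotopy equivalent to a filtered complex whose graded pieces are $(N-1)!$ copies of the Floer complex of the 0-surgery on $K$?
\end{question}

The number $(N-1)!$ is suggested by an analogy, which we do not use in any proof. The maps $f_{\{j\}}$ behave like $N$ theta functions with no common zero on an abelian variety of dimension $N-1$, and the cube behaves like their Koszul complex. Theta functions of a hyperelliptic curve are also expected to govern the higher rank blowup formula; see \cite[Section 7.1]{DX}.

\begin{question}
Can the complex $\cF$ of Theorem \ref{T3} be refined to a complex on the family of compactified Jacobians of these curves, with a pairing theorem for gluing two knot exteriors?
\end{question}

\begin{thebibliography}{DLM}
\bibitem[BS]{BS} J. Baldwin and S. Sivek, \emph{Framed instanton homology and concordance}, J. Topol. 14 (2021).
\bibitem[Be]{Be} A. Beilinson, \emph{Coherent sheaves on $\bP^n$ and problems of linear algebra}, Funct. Anal. Appl. 12 (1978).
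\bibitem[BGG]{BGG} I. Bernstein, I. Gelfand and S. Gelfand, \emph{Algebraic bundles over $\bP^n$ and problems of linear algebra}, Funct. Anal. Appl. 12 (1978).
\bibitem[BD]{BD} P. Braam and S. Donaldson, \emph{Floer's work on instanton homology, knots and surgery}, The Floer memorial volume, Birkh\"auser, 1995.
\bibitem[CDX]{CDX} L. Culler, A. Daemi and Y. Xie, \emph{Surgery, polygons and $\SU(N)$-Floer homology}, J. Topol. 13 (2020).
\bibitem[Da]{Da} J. Dadok, \emph{On the $C^\infty$ Chevalley's theorem}, Adv. Math. 44 (1982).
\bibitem[DIS]{DIS} A. Daemi, N. Iida and C. Scaduto, \emph{Rank three instantons, representations and sutures}, arXiv:2402.10448.
\bibitem[DLM]{DLM} A. Daemi, T. Lidman and M. Miller Eismeier, \emph{Filtered instanton homology and cosmetic surgery}, preprint, 2024.
\bibitem[DX]{DX} A. Daemi and Y. Xie, \emph{Sutured manifolds and polynomial invariants from higher rank bundles}, arXiv:1701.00571.
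\bibitem[Do]{Do} S. Donaldson, \emph{Floer homology groups in Yang--Mills theory}, Cambridge University Press, 2002.
\bibitem[F]{F} A. Floer, \emph{Instanton homology and Dehn surgery}, The Floer memorial volume, Birkh\"auser, 1995.
\bibitem[K]{K} P. Kronheimer, \emph{Four-manifold invariants from higher-rank bundles}, J. Differential Geom. 70 (2005).
\bibitem[KM1]{KM1} P. Kronheimer and T. Mrowka, \emph{Knot homology groups from instantons}, J. Topol. 4 (2011).
\bibitem[KM2]{KM2} P. Kronheimer and T. Mrowka, \emph{Khovanov homology is an unknot-detector}, Publ. Math. IH\'ES 113 (2011).
\bibitem[Sc]{Sc} C. Scaduto, \emph{Instantons and odd Khovanov homology}, J. Topol. 8 (2015).
\bibitem[Se]{Se} P. Seidel, \emph{A long exact sequence for symplectic Floer cohomology}, Topology 42 (2003).
\bibitem[V]{V} U. Varolgunes, \emph{Mayer--Vietoris property for relative symplectic cohomology}, Geom. Topol. 25 (2021).
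\end{thebibliography}
\end{document}
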